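\documentclass[oneside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbb X}
\newcommand{\W}{\mathbb W}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\sa}{\mathsf a}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Ai}{Ai}

\title{Airy fluctuations at the edge of interacting quantum particle systems}
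\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study ground states of two kinds of one-dimensional particle systems in a trap of size $L$. The first consists of lattice fermions with a general finite range interaction that does not bind, together with a repulsive tail of order $o(r^{-2})$. The second is the Lieb--Liniger Bose gas. The repulsion may be arbitrarily strong, and no integrability is used. We prove that on the scale $L^{1/3}$ the rightmost particles converge to the Airy point process, so that the last one has Tracy--Widom fluctuations. When the model generates a Markov process, the trajectories converge to the Airy line ensemble. This confirms predictions of Ferrari, Pr\"ahofer and Spohn and of St\'ephan.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{S1}
Our theorems are stated in Section \ref{S1.2}. We first describe the question and what is known about it.

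\subsection{Preface}\label{S1.1}
In the ground state of free fermions in a harmonic trap, the particles are distributed like the eigenvalues of the Gaussian Unitary Ensemble. The rightmost ones are therefore described by the Airy point process, and the last one by the Tracy--Widom law \cite{TW}. The shape of the trap is unimportant: see \cite{DLMS} for the physics literature and \cite{Bor,DeLa} for proofs. In imaginary time free fermions become non-colliding paths, whose edge limit is the Airy line ensemble \cite{PS,CH}. For paths in a linear potential this was shown in \cite{FSh,DS}. All of these models are determinantal.

The same limits have long been expected for particles that interact. Ferrari, Pr\"ahofer and Spohn \cite{FPS} predicted them for the atomic ledges around a crystal facet, in the presence of short range forces between the ledges. St\'ephan \cite{St} formulated the prediction for trapped quantum systems in general, with the XXZ spin chain and the Lieb--Liniger gas \cite{LL} as the main examples, and supported it by a semiclassical argument and by numerics. The heuristic reason is that the gas is dilute near its edge. The obstacle to a proof is that the edge is attached to a strongly correlated bulk, and yet must be located to within $o(L^{1/3})$ in a system of size $L$.

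Edge universality is well understood for particles with logarithmic repulsion, where loop equations are available \cite{GH,BH,HXX}. For short range interactions, edge fluctuations have recently been determined for alternating sign matrices \cite{Liao} and the domain-wall six-vertex model \cite{SixV}. These models are exactly solvable, whereas the XXZ chain and the Lieb--Liniger gas cease to be so in a trap. The characterization of the Airy line ensemble in \cite{AH} needs no formulas, but it takes a limiting Gibbs property and the approximate location of the top curve as inputs. For dilute quantum systems without a trap there are asymptotics of the energy \cite{ARS} and, at weak coupling, of correlation functions \cite{BM}. We know of no earlier proof of the above predictions for the trapped XXZ chain with $\Delta\neq0$ or for the trapped Lieb--Liniger gas at finite coupling.

In this paper we prove them for both examples and for a general class of lattice systems. We assume nothing about the phase of the bulk, and the proof obtains no information about it beyond crude energy bounds.

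The strategy is similar in spirit to the work of Dimitrov and Lolas \cite{DL} on multilevel Jack processes, which builds on that of Gorin and Shkolnikov \cite{GS}. In \cite[Sections 3.1 and 5.3]{DL} the rightmost particle is moved by one step, and an exact identity gives the mean of the resulting ratio of weights. A one-sided bound for the same ratio turns out to match the mean, which forces the ratio to be asymptotically constant. It follows, without rigidity estimates, that the particle is far from its neighbors and feels the bulk through a single number. One can then pass to the limit in the generator.

Our weights are not explicit, so we compare energies instead. The move is to delete or insert particles at the edge. The exact identity is a commutator formula for the energy cost of the move, and the one-sided bound is that no state lies below the ground state. A first comparison shows that the edge particles decouple. A second one forces the occupation number of each edge mode to be $0$ or $1$, according to whether its energy is above or below the chemical potential. This determines the limit. The last step is an asymptotic form of the uniqueness of ground states for free Fermi dynamics \cite[Section 5.3]{BR}. Other standard tools are credited where they appear.

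\subsection{The models and their edge limits}\label{S1.2}
Let $\X$ be $\Z$ or $\R$, with counting or Lebesgue measure, and put
\[
\W_n=\{x\in\X^n:x_1>\dots>x_n\},\qquad \W=\bigsqcup_{n\geq0}\W_n,\qquad \cF=L^2(\W).
\]
A unit vector $\Omega\in\cF$ defines a random configuration $X_1>X_2>\cdots$ with density $|\Omega|^2$. We set $X_i=-\infty$ if there are fewer than $i$ particles. We write $B[\Psi,\Phi]$ for the sesquilinear form of an operator $B$, antilinear in $\Psi$, and $B[\Psi]=B[\Psi,\Psi]$.

Fix $V\in C^1(\R)$ with $V(u)\to\infty$ as $|u|\to\infty$, and a point $u_*$ such that
\begin{equation}\label{edge}
V'(u_*)>0\qquad\text{and}\qquad V(u)>V(u_*)\ \text{ for all }u>u_*.
\end{equation}
Let $L\to\infty$ along a sequence, and let $u_L\to u_*$. Define
\[
U(x)=V(x/L)-V(u_L),\qquad x_L=Lu_L,
\]
and let $\cU$ be multiplication by $\sum_iU(x_i)$. Thus $V(u_L)$ is the chemical potential and $x_L$ is the last classical turning point.

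On $\Z$ we denote the fermionic annihilation operators by $a_x$ (see Section \ref{S2.1}), and we set $n_x=a_x^*a_x$ and $T=\sum_x(a_{x+1}-a_x)^*(a_{x+1}-a_x)$.

\begin{definition}\label{DefLat}
A \emph{lattice model} is a Hamiltonian
\[
H=H^0+\sum_{x<y}w(y-x)n_xn_y+\cU,\qquad H^0=\sum_{x,y}\tau(x-y)a_x^*a_y+\sum_xv_x,
\]
restricted as a quadratic form to configurations in a finite interval $\Lambda_L\subset\Z$ that contains all sites within distance $L^{1/2}$ of $x_L$. We require the following.
\begin{itemize}
\item[(A1)] $\tau$ is finitely supported, $\tau(-x)=\overline{\tau(x)}$, and $e(p)=\sum_x\tau(x)e^{ipx}$ vanishes at $p=0$.
\item[(A2)] For some $R\geq1$, each $v_x$ is a self-adjoint polynomial in $a_y,a_y^*$ with $y\in[x,x+R]$. It conserves the number of particles and vanishes on configurations with at most one particle in $[x,x+R]$. Moreover $\sup_x\|v_x\|<\infty$.
\item[(A3)] For some $c_0>0$ we have $H^0\geq c_0T$ on finitely supported vectors.
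\item[(A4)] $w\geq0$, and $r^2w(r)\to0$ as $r\to\infty$.
\end{itemize}
We put $\kappa=e''(0)/2$. Applied to one particle, (A3) gives $e'(0)=0$ and $\kappa>0$.
\end{definition}

\begin{remark}\label{RemXXZ}
Condition (A3) excludes binding. It holds whenever $v_x\geq0$, $e''(0)>0$ and $e>0$ off $2\pi\Z$, however large the $v_x$ are. It also allows attraction. Up to a constant magnetic field, the XXZ chain is $H^0=T-2\Delta\sum_xn_xn_{x+1}$. Since $(a_{x+1}-a_x)^*(a_{x+1}-a_x)\geq2n_xn_{x+1}$, condition (A3) holds for every $\Delta<1$, that is, all the way to the ferromagnetic point.
\end{remark}

\begin{definition}\label{DefLL}
The \emph{Lieb--Liniger model} with coupling $c>0$ acts on symmetric functions of $n$ real variables, identified with functions on $\W_n$, by
\[
H=\sum_{i=1}^n\big(-\partial_i^2+U(x_i)\big)+2c\sum_{i<j}\delta(x_i-x_j).
\]
Its quadratic form is given in Section \ref{S2.1}. Here we put $\kappa=1$.
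\end{definition}

In both cases let $E$ be the lowest eigenvalue of $H$ over all particle numbers, and define
\[
\ell=\big(\kappa L/V'(u_L)\big)^{1/3}.
\]
Let $\cA_1>\cA_2>\cdots$ be the stationary Airy line ensemble. The points $\cA_i(0)$ form the Airy point process, and $\cA_1(0)$ has the GUE Tracy--Widom law.

\begin{theorem}\label{Thm1}
Let $H$ be as in Definition \ref{DefLat} or \ref{DefLL}. Let $\Omega=\Omega_L$ be a ground state or, more generally, a unit vector with $H[\Omega]\leq E+o(L^{-2/3})$. Then for every $k\geq1$
\[
\Big(\frac{X_1-x_L}{\ell},\dots,\frac{X_k-x_L}{\ell}\Big)
\]
converges in law to $(\cA_1(0),\dots,\cA_k(0))$ as $L\to\infty$.
\end{theorem}

\begin{remark}
At a given chemical potential, neither the centering nor the scale depends on the interaction. One should not expect the theorem to hold when $r^2w(r)$ has a positive limit. On the line, the inverse square interaction in a harmonic trap produces the Gaussian $\beta$-ensemble with $\beta\neq2$, which has a different edge limit \cite{RRV}.
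\end{remark}

We turn to the dynamics. Call the model \emph{stochastic} if it is the Lieb--Liniger model, or a lattice model with $H^0=T+\sum_xv_x$ in which each $v_x$ is a function of the occupation numbers. In these cases $H[|\Psi|]\leq H[\Psi]$, so $e^{-tH}$ preserves positivity and there is a ground state $\Omega\geq0$ with a definite number of particles. It defines a stationary Markov process $X(t)$ through
\begin{equation}\label{Markov}
\E\prod_{i=1}^mF_i(X(t_i))=\big\langle\Omega,F_1e^{-(t_2-t_1)(H-E)}F_2\cdots e^{-(t_m-t_{m-1})(H-E)}F_m\Omega\big\rangle
\end{equation}
for $t_1<\dots<t_m$ and bounded $F_i$. On the lattice the $i$-th particle jumps by $\pm1$ at rate $\Omega(x\pm\mathbf e_i)/\Omega(x)$. The paths are non-colliding random walks, reweighted by the time integral of the potential and the interaction, and they model the ledges of \cite{FPS}. In the next statement we replace lattice paths by their linear interpolations between integer times. On the line we take the continuous version of $X$, which exists by Lemma \ref{LemMom}.

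\begin{theorem}\label{Thm2}
For a stochastic model and every $k\geq1$, the process
\[
\Big(\frac{X_1(\ell^2t)-x_L}{\ell},\dots,\frac{X_k(\ell^2t)-x_L}{\ell}\Big),\qquad t\in\R,
\]
converges in law to $(\cA_1,\dots,\cA_k)$, in the topology of uniform convergence on compact sets.
\end{theorem}

\begin{remark}
For the remaining models there is no Markov process, but the correlation functions in imaginary time still converge to those of $\cA$. See Proposition \ref{PropMulti}.
\end{remark}

So far the chemical potential has been prescribed, as is natural for a spin chain in a magnetic field. For the Bose gas we can also prescribe the number of particles. We do not claim the analogous statement for general lattice models.

\begin{corollary}\label{Cor}
Let $V\in C^1(\R)$ tend to $\infty$ at $\pm\infty$, with $V\geq V(0)=0$ and $V'>0$ on $(0,\infty)$. Fix $c>0$, and let $E_n$ be the ground state energy of $n$ Lieb--Liniger bosons in the potential $V(x/N)$. For large $N$ the equation $V(u_N)=E_N-E_{N-1}$ has a solution $u_N$ in a fixed compact subset of $(0,\infty)$. With $L=N$, the conclusions of Theorems \ref{Thm1} and \ref{Thm2} hold for the $N$-particle ground state.
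\end{corollary}

\subsection{Outline}
Section \ref{S2} sets up a common formalism for the two models. In Section \ref{S3} we state two estimates at the edge and deduce Theorem \ref{Thm1} from them. Theorem \ref{Thm2} is proved in Section \ref{S4}. The two estimates and Corollary \ref{Cor} are proved in Section \ref{S5}.

\section{Particle systems in Fock space}\label{S2}
This section collects notation and elementary inequalities. Constants denoted by $C$ may change from line to line and never depend on $L$.

\subsection{General definitions}\label{S2.1}
For $y\in\W$ and $x\in\X$, let $y\cup x$ be the configuration with $x$ added, and let $\sigma(x,y)=(-1)^{\#\{i:\,y_i>x\}}$. Set
\[
(b_x\Psi)(y)=\Psi(y\cup x),\qquad (a_x\Psi)(y)=\sigma(x,y)\Psi(y\cup x).
\]
At a configuration with a repeated point, $\Psi$ is taken to be zero on $\Z$ and to be the boundary trace on $\R$. For $f\in L^2(\X)$ put $a(f)=\int\overline{f(x)}a_x\,dx$. Its adjoint is
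\begin{equation}\label{create}
(a^*(f)\Phi)(x_1,\dots,x_{n+1})=\sum_j(-1)^{j-1}f(x_j)\Phi(x_1,\dots,\widehat{x_j},\dots,x_{n+1}).
\end{equation}
Antisymmetric extension identifies $\cF$ with the fermionic Fock space, and these operators with the usual ones. Hence
\[
\{a(f),a^*(g)\}=\langle f,g\rangle,\qquad \{a(f),a(g)\}=0,\qquad \|a(f)\|=\|f\|.
\]
Following Girardeau \cite{Gir}, we use them for the Bose gas as well.

For an interval $I\subset\R$ let $\cN_I$ be the number of particles in $I$. Define the \emph{local energy} by
\begin{align*}
T_I[\Psi]&=\sum_{x,x+1\in I\cap\Z}\|(a_{x+1}-a_x)\Psi\|^2=\sum_{x,x+1\in I\cap\Z}\|(b_{x+1}-b_x)\Psi\|^2&&\text{on }\Z,\\
T_I[\Psi]&=\int_I\big(\|\partial_xb_x\Psi\|^2+c\|b_x^2\Psi\|^2\big)dx&&\text{on }\R.
\end{align*}
The two lattice sums agree because $\sigma(x,y)=\sigma(x+1,y)$ when $x+1\notin y$. If $J$ runs over disjoint subintervals of $I$, then $\sum_JT_J\leq T_I$. The Lieb--Liniger form is $T_\R+\cU$. With $n$ particles its domain consists of those $\Psi\in H^1(\W_n)$ for which $\cU[\Psi]<\infty$, and the associated operator has compact resolvent.

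The Airy operator $A=-d^2/ds^2+s$ is essentially self-adjoint on $C_c^\infty(\R)$ \cite[Theorem X.38]{RS}. It has no eigenvalues, and it is diagonalized by the functions $\Ai(\cdot+\lambda)$, which correspond to the spectral values $-\lambda$. Let $\Pi=\one_{A<0}$, and define bounded operators
\begin{equation}\label{kernel}
K_{t,t'}=e^{(t-t')A}\Pi\quad\text{for }t\geq t',\qquad K_{t,t'}=e^{(t-t')A}(\Pi-1)\quad\text{for }t<t'.
\end{equation}
Each has a continuous integral kernel, and together they form the extended Airy kernel. The Airy line ensemble is the ordered family of continuous curves whose values at any times $t_1<\dots<t_m$ form a determinantal process with this kernel \cite{PS,CH}. Thus, for compactly supported measurable $g_i:\R\to[0,1]$,
\begin{equation}\label{Fred}
\E\prod_{i,k}\big(1-g_i(\cA_k(t_i))\big)=\sum_{n\geq0}\frac{(-1)^n}{n!}\sum_{i_1,\dots,i_n}\int_{\R^n}\det\big[K_{t_{i_p},t_{i_q}}(s_p,s_q)\big]_{p,q=1}^n\prod_pg_{i_p}(s_p)\,ds_p.
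\end{equation}

\subsection{Local exclusion}\label{S2.2}
For a bounded interval $J$, let $f_J$ be the normalized indicator of $J\cap\X$ (zero if this set is empty), and let $\nu_J=a^*(f_J)a(f_J)$. This is a projection, and $\cN_J-\nu_J$ has spectrum in $\Z_{\geq0}$. For disjoint intervals $J$, all the operators $\cN_J$ and $\nu_J$ commute. The following bounds are of a type familiar from the theory of Lieb--Thirring inequalities; compare \cite{LS}.

\begin{lemma}\label{LemExcl}
In both models, for an interval $J$ of length $r$ and any $\lambda>0$,
\begin{align}
\one_{\cN_J\geq2}\leq\cN_J-\nu_J&\leq C(r+r^2)T_J,\label{Poinc}\\
\lambda\cN_J&\leq T_J+\lambda+C(\lambda^{3/2}+\lambda^2)r.\label{Excl}
\end{align}
On the lattice we also have
\begin{equation}\label{Hardy}
\sum_{x<y,\ x,y\in J}\frac{n_xn_y}{(y-x)^2}\leq8T_J.
\end{equation}
\end{lemma}

\begin{proof}
The first inequality in \eqref{Poinc} follows from $\nu_J\leq1$. For $y\in\W$ write $\psi_y(x)=\Psi(y\cup x)$, and let $D_y$ be the Dirichlet integral (or sum) of $\psi_y$ over $J$. Then $|\psi_y(x)-\psi_y(x')|^2\leq rD_y$ for $x,x'\in J$. The quantity $(\cN_J-\nu_J)[\Psi]$ is the integral over $y$ of the squared distance in $L^2(J\cap\X)$ from $\sigma(\cdot,y)\psi_y$ to the constants.

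If $y$ has no point in $J$, then $\sigma(\cdot,y)$ is constant on $J$, and this squared distance is at most $r(r+1)D_y$. If $y$ has a point $y_i\in J$, we compare with the constant zero and get the bound $2r(r+1)D_y+2r|\psi_y(y_i)|^2$. The last term vanishes on the lattice. On the line we have
\[
\int_\W\sum_{i:\,y_i\in J}|\psi_y(y_i)|^2dy=\int_J\|b_x^2\Psi\|^2dx.
\]
This proves \eqref{Poinc}.

For \eqref{Excl}, choose $\rho>0$ with $C(\rho+\rho^2)\lambda=1$, where $C$ is the constant in \eqref{Poinc}. Cut $J$ into at most $1+r/\rho$ intervals $J'$ of length at most $\rho$. Each satisfies $\lambda\cN_{J'}\leq\lambda+T_{J'}$. Sum over $J'$ and use $1/\rho\leq C'(\lambda^{1/2}+\lambda)$.

On the lattice $\psi_y$ vanishes on $y$. The discrete Hardy inequality says that $\sum_{g=1}^mg^{-2}|\psi(g)|^2\leq4\sum_{g=1}^m|\psi(g)-\psi(g-1)|^2$ when $\psi(0)=0$. Apply it from each point of $y\cap J$ up to the next one, or up to the right end of $J$, and sum over $y$. We get $\sum_ig_i^{-2}\leq4T_J$, where the $g_i$ are the gaps between consecutive particles in $J$. By convexity,
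\[
(g_{i+1}+\dots+g_{i+k})^{-2}\leq k^{-3}(g_{i+1}^{-2}+\dots+g_{i+k}^{-2}).
\]
Summing over $i$ and $k$ gives \eqref{Hardy}.
\end{proof}

For fixed $L$ we have $U\geq1-\lambda\one_J$ for some $\lambda$ and some bounded $J$. By \eqref{Excl}, the Lieb--Liniger energy of $n$ particles then tends to infinity with $n$. So $E$ is finite and is an eigenvalue.

\subsection{Splitting a state}\label{S2.3}
We recall localization in Fock space; see \cite{Lew} and the references there. Let $\chi,\eta:\X\to[0,1]$ satisfy $\chi^2+\eta^2=1$. For $z\in\W$ put
\[
\Psi^z(y)=\pm\,\Psi(y\cup z)\prod_i\chi(y_i)\prod_j\eta(z_j),
\]
where the sign is $\prod_j\sigma(z_j,y)$ on $\Z$ and $+$ on $\R$. Summing over the ways to split a configuration in two gives $\int_\W\langle\Psi^z,\Phi^z\rangle dz=\langle\Psi,\Phi\rangle$. We write
\[
B^\chi[\Psi]=\int_\W B[\Psi^z]\,dz,
\]
and define $B^\eta$ by exchanging $\chi$ and $\eta$. The map $B\mapsto B^\chi$ preserves inequalities and constants. We have $b_x\Psi^z=\chi(x)(b_x\Psi)^z$ on $\R$, and $a_x\Psi^z=(-1)^{\#z}\chi(x)(a_x\Psi)^z$ on $\Z$. Hence, for a normally ordered expression $B$ that conserves the particle number, $B^\chi$ is obtained by multiplying each field operator at $x$ by $\chi(x)$.

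\section{Fixed time limit}\label{S3}
Here we prove Theorem \ref{Thm1}, treating both models at once. From now on $L$ is assumed to be large.

\subsection{Preliminaries for Theorem \ref{Thm1}}\label{S3.1}
We measure energy above the ground state in units of $\kappa\ell^{-2}$, and set
\[
\cH=\kappa^{-1}\ell^2(H-E)\geq0,\qquad G=(1+\cH)^{-1},\qquad P_M=\one_{\cH\leq M},\qquad \|\Psi\|_+^2=\|\Psi\|^2+\cH[\Psi].
\]
On the lattice these operators act on vectors supported on configurations in $\Lambda_L$. For $j\in\Z$ let $I_j=[x_L-j\ell,\infty)$.

For $\phi\in L^2(\R)$ define $(\iota\phi)(x)=\ell^{-1/2}\phi((x-x_L)/\ell)$ on the line. On the lattice, $(\iota\phi)(x)$ is the average of this function over $[x,x+1)$ if $x\in\Lambda_L$, and is zero otherwise. In both cases
\begin{equation}\label{iota}
\|\iota\phi\|\leq\|\phi\|,\qquad \langle\iota\phi,\iota\psi\rangle\to\langle\phi,\psi\rangle.
\end{equation}
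Put $\sa(\phi)=a(\iota\phi)$. The next two propositions contain everything that we need to know about $H$. They are proved in Section \ref{S5}.

\begin{proposition}\label{PropA}
For all $\Psi$ in the form domain of $\cH$ and all integers $1\leq j\leq\ell^2$,
\[
T_{I_j}[\Psi]\leq Cj^{5/2}\ell^{-2}\|\Psi\|_+^2,\qquad \cN_{I_j}[\Psi]\leq Cj^{3/2}\|\Psi\|_+^2,\qquad \cN_{I_{-j}}[\Psi]\leq Cj^{-1}\|\Psi\|_+^2.
\]
\end{proposition}

\begin{remark}
For a stochastic lattice model, let $r_i=\Omega(X+\mathbf e_i)/\Omega(X)$, so that $r_i^2$ is the ratio of weights for a shift of the $i$-th particle. Then $\E\sum_{i:X_i\in I_j}(r_i-1)^2\leq T_{I_j}[\Omega]$. The first bound therefore says that these ratios are asymptotically constant, which is the counterpart of the conclusion reached in \cite[Section 3.1]{DL}.
\end{remark}

\begin{proposition}\label{PropB}
For every $\phi\in C_c^\infty(\R)$ there are operators $B_L$ with $\|B_L\|\to0$ such that
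\[
\sa^*(\phi)G-G\sa^*(\phi)=G\sa^*(A\phi)G+G^{1/2}B_LG^{1/2}.
\]
\end{proposition}

Formally, the left side equals $G[\cH,\sa^*(\phi)]G$. So Proposition \ref{PropB} says that a particle inserted at the edge evolves according to $A$ alone.

\subsection{One particle analysis}\label{S3.2}
Call a bounded sequence of vectors $\Psi=\Psi_L$ \emph{low-lying} if
\[
\lim_{M\to\infty}\limsup_{L\to\infty}\|(1-P_M)\Psi_L\|=0.
\]
Such sequences form a vector space. It is preserved by $e^{-t\cH}$ for $t\geq0$, and it is closed for the seminorm $\limsup_L\|\Psi_L\|$. We write $\Psi\approx\Phi$ if $\|\Psi_L-\Phi_L\|\to0$. The vectors $\Omega$ of Theorem \ref{Thm1} satisfy $\cH[\Omega]\to0$. Hence $\Omega$ is low-lying and $e^{-t\cH}\Omega\approx\Omega$.

Let $\mathcal D\subset L^2(\R)$ be the dense subspace of functions whose spectral measure with respect to $A$ has compact support.

\begin{lemma}\label{LemEvol}
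Let $\Psi$ be low-lying. Then $\sa(\phi)\Psi$ and $\sa^*(\phi)\Psi$ are low-lying for every $\phi\in L^2(\R)$. If $\phi\in\mathcal D$ and $t\geq0$, then
\begin{equation}\label{evol}
e^{-t\cH}\sa^*(\phi)\Psi\approx\sa^*(e^{-tA}\phi)e^{-t\cH}\Psi,\qquad e^{-t\cH}\sa(\phi)\Psi\approx\sa(e^{tA}\phi)e^{-t\cH}\Psi.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{iota} it suffices to prove the first claim for $\phi\in C_c^\infty$. Let $Y$ be $\sa(\phi)$ or $\sa^*(\phi)$. Proposition \ref{PropB} gives $YG=GY+G^{1/2}SG^{1/2}$ with $\|S\|\leq C$. Multiplying by $1-P_M$ on the left and by $G^{-1}P_m$ on the right, we find
\[
\|(1-P_M)YP_m\|\leq\frac{1+m}{1+M}\|\phi\|+C\Big(\frac{1+m}{1+M}\Big)^{1/2}.
\]
Split $\Psi=P_m\Psi+(1-P_m)\Psi$, and let $L$, $M$ and $m$ tend to infinity in this order. This shows that $Y\Psi$ is low-lying.

For $\phi$ in the domain of $A$ put
\[
D(\phi)=\sa^*(\phi)G-G\sa^*(\phi)-G\sa^*(A\phi)G.
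\]
We have $\|D(\phi)\|\leq2\|\phi\|+\|A\phi\|$, and $C_c^\infty$ is a core for $A$. So Proposition \ref{PropB} implies $\|D(\phi)\|\to0$ for every such $\phi$. Now let $\phi\in\mathcal D$ and $\phi_s=e^{-(t-s)A}\phi$. Since $\cH G=1-G$, for $0<s<t$ we have
\[
\frac{d}{ds}\Big(e^{-s\cH}G\,\sa^*(\phi_s)\,Ge^{-(t-s)\cH}\Big)=-e^{-s\cH}D(\phi_s)e^{-(t-s)\cH}.
\]
Integrating and using dominated convergence, we get $\|GZG\|\to0$, where
\[
Z=e^{-t\cH}\sa^*(\phi)-\sa^*(e^{-tA}\phi)e^{-t\cH}.
\]
The operators $Z$ are uniformly bounded, and
\[
\|Z\Psi\|\leq\|(1-P_M)Z\Psi\|+(1+M)^2\|GZG\|\,\|\Psi\|+\|Z\|\,\|(1-P_M)\Psi\|.
\]
Both $\Psi$ and $Z\Psi$ are low-lying, so $Z\Psi\approx0$. The same argument gives $Z^*\Psi\approx0$, which is the second relation in \eqref{evol} after $\phi$ is replaced by $e^{tA}\phi$.
\end{proof}

We now play these relations against the one-sided bound $\cH\geq0$.

\begin{lemma}\label{LemSat}
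For every $\phi\in L^2(\R)$ we have $\sa^*(\Pi\phi)\Omega\approx0$ and $\sa((1-\Pi)\phi)\Omega\approx0$. Consequently, for all $\phi_p,\psi_p\in L^2(\R)$,
\begin{equation}\label{Wick}
\lim_{L\to\infty}\big\langle\Omega,\sa^*(\phi_1)\sa(\psi_1)\cdots\sa^*(\phi_n)\sa(\psi_n)\Omega\big\rangle=\det\big[\langle\psi_p,(\Pi-\one_{p<q})\phi_q\rangle\big]_{p,q=1}^n.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\phi\in\mathcal D$ has spectral support in $(-\infty,-\delta]$ with $\delta>0$. By \eqref{evol},
\[
\sa^*(\phi)\Omega\approx e^{-t\cH}\sa^*(e^{tA}\phi)\Omega.
\]
Because $\cH\geq0$, the right side has norm at most $e^{-t\delta}\|\phi\|$. As $t$ is arbitrary, $\sa^*(\phi)\Omega\approx0$. If instead the spectral support lies in $[\delta,\infty)$, then $\sa(\phi)\Omega\approx e^{-t\cH}\sa(e^{-tA}\phi)\Omega$ gives $\sa(\phi)\Omega\approx0$ in the same way. Since $0$ is not an eigenvalue of $A$, these two families of functions are dense in the ranges of $\Pi$ and $1-\Pi$. This proves the first claim.

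Split the argument of each factor in \eqref{Wick} according to $1=\Pi+(1-\Pi)$. One of the two resulting operators annihilates $\Omega$ in the limit, and so does the adjoint of the other. All the operators are uniformly bounded, and their anticommutators are scalars that converge by \eqref{iota}. Anticommuting the operators of the first kind to the right therefore gives Wick's formula with an error $o(1)$. The only nonzero limiting pairings are
\[
\langle\Omega,\sa^*(\phi)\sa(\psi)\Omega\rangle\to\langle\psi,\Pi\phi\rangle,\qquad
\langle\Omega,\sa(\psi)\sa^*(\phi)\Omega\rangle\to\langle\psi,(1-\Pi)\phi\rangle,
\]
and the signed sum over pairings is the determinant in \eqref{Wick}.
\end{proof}

\subsection{Proof of Theorem \ref{Thm1}}\label{S3.3}
It remains to express particle counts through the operators $\sa(\phi)$. By a \emph{test function} we mean a right-continuous step function $g:\R\to[0,1]$ that has finitely many jumps and vanishes on $(-\infty,-j)$ for some integer $j\geq1$. Let $\cM(g)$ be multiplication by
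\[
\prod_i\big(1-g((x_i-x_L)/\ell)\big).
\]
For an integer $S\geq1$ and $\delta>0$, let $\cP$ be a partition of $[-j,S)$ into intervals $J=[s,s')$ of length at most $\delta$, on each of which $g$ has a constant value $g_J$. Put $J_L=x_L+\ell J$ and $\phi_J=|J|^{-1/2}\one_J$, and define
\[
\cM_\cP(g)=\prod_{J\in\cP}(1-g_J\nu_{J_L}).
\]
Since $\|f_{J_L}-\iota\phi_J\|\to0$, we have
\begin{equation}\label{nu}
\|\nu_{J_L}-\sa^*(\phi_J)\sa(\phi_J)\|\to0.
\end{equation}

\begin{lemma}\label{LemMesh}
If $\Psi$ is low-lying, then so is $\cM(g)\Psi$, and
\[
\limsup_{L\to\infty}\|(\cM(g)-\cM_\cP(g))\Psi\|\to0\qquad\text{as }\delta\to0\text{ and }S\to\infty.
\]
\end{lemma}

\begin{proof}
The operators $\cM(g)$ and $\cM_\cP(g)$ lie between $0$ and $1$. They commute with
\[
Q=\cN_{I_{-S}}+\sum_{J\in\cP}(\cN_{J_L}-\nu_{J_L}),
\]
whose spectrum is contained in $\Z_{\geq0}$, and they agree on its kernel. By \eqref{Poinc} and Proposition \ref{PropA},
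\[
\|(\cM(g)-\cM_\cP(g))P_M\Psi\|^2\leq Q[P_M\Psi]\leq C\big(S^{-1}+\delta/\ell+\delta^2\big)(1+M)\|\Psi\|^2,
\]
where $C$ depends on $j$ but not on $\cP$. As $\Psi$ is low-lying, the stated limit follows. Each $\cM_\cP(g)\Psi$ is low-lying by \eqref{nu} and Lemma \ref{LemEvol}, and hence so is $\cM(g)\Psi$.
\end{proof}

The functions $\phi_J$ are orthonormal. Expanding the product and using \eqref{nu} and \eqref{Wick}, we obtain
\begin{equation}\label{mesh}
\lim_{L\to\infty}\langle\Omega,\cM_\cP(g)\Omega\rangle=\sum_{\mathcal Q\subset\cP}\det\big[\langle\phi_J,\Pi\phi_{J'}\rangle\big]_{J,J'\in\mathcal Q}\prod_{J\in\mathcal Q}(-g_J).
\end{equation}
The right side is the series \eqref{Fred} with $m=1$ and $g_1=g\one_{(-\infty,S)}$, except that the kernel has been replaced by its averages over the rectangles $J\times J'$. For fixed $S$ the averaged kernel converges uniformly as $\delta\to0$. Hadamard's inequality dominates the series, so \eqref{mesh} converges to the left side of \eqref{Fred}. Letting $S\to\infty$ and using Lemma \ref{LemMesh}, we conclude that
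\[
\lim_{L\to\infty}\E\prod_i\Big(1-g\Big(\frac{X_i-x_L}{\ell}\Big)\Big)=\E\prod_i\big(1-g(\cA_i(0))\big).
\]
For any $s_1<\dots<s_m$, this is the convergence of the joint generating function of the numbers of rescaled particles in $[s_1,s_2),\dots,[s_m,\infty)$. The limiting numbers are almost surely finite, so the numbers converge jointly in law. The $i$-th particle lies in $[s,\infty)$ exactly when this half-line contains at least $i$ particles. Theorem \ref{Thm1} follows.\qed

\section{Dynamic limit}\label{S4}
We now prove Theorem \ref{Thm2}. The finite dimensional distributions are identified with the lemmas of Section \ref{S3}, and tightness comes from a moment bound.

\subsection{Preliminaries for Theorem \ref{Thm2}}

\begin{proposition}\label{PropMulti}
In the setting of Theorem \ref{Thm1}, let $g_1,\dots,g_m$ be test functions and let $t_1<\dots<t_m$. Then
\[
\lim_{L\to\infty}\big\langle\Omega,\cM(g_1)e^{-(t_2-t_1)\cH}\cM(g_2)\cdots e^{-(t_m-t_{m-1})\cH}\cM(g_m)\Omega\big\rangle=\E\prod_{i,k}\big(1-g_i(\cA_k(t_i))\big).
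\]
\end{proposition}

\begin{proof}
Let $0=\theta_1\leq\dots\leq\theta_n$, let $\phi_1,\dots,\phi_n\in L^2(\R)$, and write $N_p=\sa^*(\phi_p)\sa(\phi_p)$. We claim that
\begin{equation}\label{Wick2}
\big\langle\Omega,N_1e^{-(\theta_2-\theta_1)\cH}N_2\cdots e^{-(\theta_n-\theta_{n-1})\cH}N_n\Omega\big\rangle\to\det\big[\langle\phi_p,e^{(\theta_p-\theta_q)A}(\Pi-\one_{p<q})\phi_q\rangle\big].
\end{equation}
If all $\phi_p$ lie in $\mathcal D$, we move the semigroups to the right with Lemma \ref{LemEvol} until they act on $\Omega$. This replaces $N_p$ by $\sa^*(e^{-\theta_pA}\phi_p)\sa(e^{\theta_pA}\phi_p)$, and \eqref{Wick} gives the claim. The operators inside the determinant are contractions, so both sides of \eqref{Wick2} are continuous in the $\phi_p\in L^2$, uniformly in $L$. The claim follows in general.

Suppose that distinct indices with equal times carry orthogonal functions. By \eqref{kernel}, the entries in \eqref{Wick2} are then $\langle\phi_p,K_{\theta_p,\theta_q}\phi_q\rangle$.

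Choose a partition $\cP$ suitable for all the $g_i$, and replace $\cM(g_i)$ by $\cM_\cP(g_i)$ one at a time, from left to right. At each step the operators on the left are contractions, and the vector on the right is low-lying and does not depend on $\cP$. By Lemma \ref{LemMesh}, the upper limit of the total error tends to zero as $\delta\to0$ and $S\to\infty$. After the replacement, \eqref{nu} and \eqref{Wick2} show that the limit as $L\to\infty$ is the series \eqref{Fred} for the functions $g_i\one_{(-\infty,S)}$, with each kernel averaged over the rectangles $J\times J'$. We let $\delta\to0$ and then $S\to\infty$, exactly as after \eqref{mesh}.
\end{proof}

The next lemma uses the exponential weight method of Davies \cite{Dav}.

\begin{lemma}\label{LemMom}
For the process \eqref{Markov} and any of its particles, $\E|X_i(t)-X_i(0)|^4\leq Ct^2$ on the line, and $\E|X_i(t)-X_i(0)|^4\leq C\max(t^2,1)$ on the lattice.
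\end{lemma}

\begin{proof}
Let $F(x)=\max(-M,\min(x_i,M))$ and $\theta\in\R$. Put $\gamma=\theta^2$ on the line and $\gamma=2(\cosh\theta-1)$ on the lattice. Then
\begin{equation}\label{twist}
\operatorname{Re}\,(H-E)[e^{\theta F}\Psi,e^{-\theta F}\Psi]\geq(H-E)[\Psi]-\gamma\|\Psi\|^2\geq-\gamma\|\Psi\|^2.
\end{equation}
On the line this holds because $|\nabla F|\leq1$. On the lattice, the left side is the form whose matrix entries are those of $H-E$ multiplied by $\cosh\theta(F(x)-F(x'))$. In each row at most two entries change, each by at most $\cosh\theta-1$.

By \eqref{twist}, the vectors $\Psi_t=e^{-\theta F}e^{-t(H-E)}e^{\theta F}\Omega$ satisfy $\frac{d}{dt}\|\Psi_t\|^2\leq2\gamma\|\Psi_t\|^2$. Therefore
\[
\E\,e^{\theta(F(X(t))-F(X(0)))}=\langle\Omega,\Psi_t\rangle\leq e^{\gamma t}.
\]
Fatou's lemma allows us to replace $F$ by $x_i$. Now take $\theta=\pm t^{-1/2}$ on the line and $\theta=\pm\max(t,1)^{-1/2}$ on the lattice.
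\end{proof}

\subsection{Proof of Theorem \ref{Thm2}}
For stochastic models $\kappa=1$, so $e^{-t\cH}=e^{-\ell^2t(H-E)}$. By \eqref{Markov}, Proposition \ref{PropMulti} gives the convergence of the joint generating functions of particle counts at finitely many times. As in Section \ref{S3.3}, the finite dimensional distributions of the $k$ rightmost rescaled paths converge to those of $(\cA_1,\dots,\cA_k)$. In particular, there are at least $k$ particles when $L$ is large.

By Lemma \ref{LemMom}, interpolating a lattice path changes its rescaled value at a given time by $O(\ell^{-1})$ in $L^4$. So the finite dimensional limits are unaffected. The same lemma and stationarity show that the continuous rescaled paths $Y_i$ satisfy
\[
\E|Y_i(t)-Y_i(s)|^4\leq C|t-s|^2\qquad\text{for all }s,t.
\]
For lattice paths and $|t-s|<\ell^{-2}$, we use here that the interpolation is linear. The variables $Y_i(0)$ are tight, so the Kolmogorov--Chentsov criterion gives tightness of the paths. This completes the proof.\qed

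\section{Energy estimates at the edge}\label{S5}
In this section we supply the proofs that were postponed. The proofs of Propositions \ref{PropA} and \ref{PropB} rely on Section \ref{S2} only.

\subsection{Proof of Proposition \ref{PropA}}
The idea is to delete all the particles to the right of $x_L-j\ell$ and to use that the energy cannot drop below $E$. Since $L/\ell^3$ has a positive limit, \eqref{edge} and the growth of $V$ give a constant $c_1>0$ such that
\begin{equation}\label{Ubounds}
\ell^2U(x_L+\ell s)\geq c_1\min(s,\ell^2),\qquad \ell^2U(x_L-\ell s)\geq-C\min(s,\ell^2)\qquad\text{for }s\geq0.
\end{equation}
All the forms in the proposition conserve the particle number. We may therefore assume that $\Psi$ is a unit vector with a definite number of particles.

Fix an integer $j\geq1$ and let $J=I_{j+1}\setminus I_j$, an interval of length $\ell$. Choose smooth $\chi,\eta$ as in Section \ref{S2.3}, with derivatives bounded by $C/\ell$, such that $\chi=0$ to the left of the middle third of $J$ and $\chi=1$ to the right of it. We claim that
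\begin{equation}\label{split}
H^\chi+H^\eta\leq H+CT_J+C\ell^{-2}\cN_J.
\end{equation}
The potential splits exactly: $\cU^\chi+\cU^\eta=\cU$. On the line, the gradient terms split with the error $\sum_i(\chi'^2+\eta'^2)(x_i)\leq C\ell^{-2}\cN_J$. The contact term does not increase, because $\chi^4+\eta^4\leq1$.

On the lattice, the $w$-term does not increase, because $w\geq0$ and $\chi(x)^2\chi(y)^2+\eta(x)^2\eta(y)^2\leq1$. The coefficient $\tau(x-y)$ is multiplied by
\[
\chi(x)\chi(y)+\eta(x)\eta(y)=1-\tfrac12(\chi(x)-\chi(y))^2-\tfrac12(\eta(x)-\eta(y))^2,
\]
which causes an error of at most $C\ell^{-2}\cN_J$. If $[x,x+R]$ misses the middle third of $J$, then $v_x^\chi+v_x^\eta=v_x$, since $v_x$ has no constant term in normal order. The remaining $v_x$ are supported in $J$. By (A2) and \eqref{Poinc}, their sum $v$ satisfies $\pm v\leq CT_J$. Finally, $T_J^\chi$ and $T_J^\eta$ are at most $2T_J+C\ell^{-2}\cN_J$. This bounds $v^\chi+v^\eta-v$ and proves \eqref{split}.

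Define
\[
k_j=\ell^2T_{I_j}[\Psi]+\ell^2\int_\W|\Psi(x)|^2\sum_{i:\,x_i\geq x_L}U(x_i)\,dx.
\]
This sequence is nonnegative and nondecreasing, and it is bounded for fixed $L$ and $\Psi$. Also $\ell^2T_J[\Psi]\leq k_{j+1}-k_j$. Let $J'=I_{j+1}\setminus I_0$ and $\lambda_j=\min(j\ell^{-2},1)$. Using \eqref{Ubounds}, and (A3) and (A4) on the lattice, we have
\[
H^\eta[\Psi]\geq E,\qquad H^\chi[\Psi]\geq\min(c_0,1)\,\ell^{-2}k_j-C\lambda_j\cN_{J'}[\Psi],
\]
with $c_0=1$ on the line. Inserting these bounds into \eqref{split} gives
\[
k_j\leq C_1(k_{j+1}-k_j)+C_1\ell^2\lambda_j\cN_{J'}[\Psi]+C_1\|\Psi\|_+^2,
\]
where $C_1$ does not depend on $j$. Apply \eqref{Excl} to $J'$ with $\lambda=2C_1\lambda_j$. This $\lambda$ is bounded and $J'$ has length $(j+1)\ell$, so
\[
C_1\ell^2\lambda_j\cN_{J'}[\Psi]\leq\tfrac12k_{j+1}+Cj^{5/2}.
\]
We arrive at
\[
k_j\leq\vartheta k_{j+1}+Cj^{5/2}\|\Psi\|_+^2,\qquad \vartheta=\frac{C_1+1/2}{C_1+1}<1.
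\]
We iterate, as in the hole-filling argument of elliptic regularity theory \cite{Wid}. Since $k_j$ is bounded,
\[
k_j\leq C\|\Psi\|_+^2\sum_{m\geq0}\vartheta^m(j+m)^{5/2}\leq Cj^{5/2}\|\Psi\|_+^2.
\]
This is the first bound of the proposition. For $j\leq\ell^2$, \eqref{Ubounds} gives $c_1j\,\cN_{I_{-j}}[\Psi]\leq k_1$, which is the third. For the second, apply \eqref{Excl} to $I_j\setminus I_{-1}$ with $\lambda=j\ell^{-2}$, and add the bound for $\cN_{I_{-1}}$.\qed

\subsection{Proof of Proposition \ref{PropB}}
By linearity we may take $\phi$ real. Let $f=\iota\phi$. Constants may now depend on $\phi$. We have
\begin{equation}\label{fbounds}
|f|\leq C\ell^{-1/2},\qquad |\nabla f|\leq C\ell^{-3/2},
\end{equation}
where $\nabla$ is the derivative or the first difference. There is a fixed integer $j$ such that the interval $I=[x_L-j\ell,x_L+j\ell]$ contains every point within distance $\ell$ of the support of $f$. By Proposition \ref{PropA},
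\begin{equation}\label{local}
T_I[\Psi]\leq C\ell^{-2}\|\Psi\|_+^2,\qquad \cN_I[\Psi]\leq C\|\Psi\|_+^2.
\end{equation}

Let $h$ be the one-particle Hamiltonian, so that $hf=\tau*f+Uf$ on $\Z$ and $hf=-f''+Uf$ on $\R$. The choice of $\ell$ gives $\kappa^{-1}\ell^2U(x_L+\ell s)\to s$ locally uniformly. Together with Taylor's formula, and $e(0)=e'(0)=0$ on the lattice, this yields
\begin{equation}\label{onebody}
\|\kappa^{-1}\ell^2hf-\iota A\phi\|\to0.
\end{equation}
For $\Phi$ and $\Psi$ in the form domain, with $n$ and $n+1$ particles respectively, define
\[
\cR(\Psi,\Phi)=H[\Psi,a^*(f)\Phi]-H[a(f)\Psi,\Phi]-\langle\Psi,a^*(hf)\Phi\rangle.
\]
We will show that this is well defined and that, uniformly in $n$,
\begin{equation}\label{goal}
|\cR(\Psi,\Phi)|\leq o(\ell^{-2})\|\Psi\|_+\|\Phi\|_+.
\end{equation}
Granting this, let $B_L$ be the operator that raises the particle number by one and has the form
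\[
\kappa^{-1}\ell^2\,\cR(G^{1/2}\Psi,G^{1/2}\Phi)+\big\langle G^{1/2}\Psi,a^*(\kappa^{-1}\ell^2hf-\iota A\phi)G^{1/2}\Phi\big\rangle.
\]
Since $\|G^{1/2}\Psi\|_+=\|\Psi\|$, \eqref{onebody} and \eqref{goal} give $\|B_L\|\to0$. Writing out $\cR(G\Psi,G\Phi)$ gives the identity in the proposition. It remains to prove \eqref{goal}.

\medskip
\noindent\emph{The lattice: finite range terms.} Let $W=\sum_{x<y}w(y-x)n_xn_y$. The one-body terms cancel in $\cR$, so
\[
\cR(\Psi,\Phi)=\sum_x\langle\Psi,[v_x,a^*(f)]\Phi\rangle+\langle\Psi,[W,a^*(f)]\Phi\rangle.
\]
Fix $x$, and put $J=[x,x+R]$, $Q=\one_{\cN_J\geq2}$ and $Y=a^*(f\one_J)$. Then $\|Y\|\leq C\ell^{-1/2}$. By (A2) we have $v_x=Qv_xQ$ and $[v_x,a^*(f)]=[v_x,Y]$. Also $YQ=QYQ$. Hence
\[
|\langle\Psi,[v_x,a^*(f)]\Phi\rangle|\leq C\|Q\Psi\|\big(\|QY\Phi\|+\ell^{-1/2}\|Q\Phi\|\big).
\]
By \eqref{Poinc}, $Q\leq CT_J$. Let $\Phi'=\one_{\cN_J\geq1}\Phi$, so that $QY\Phi=QY\Phi'$ and $\|\Phi'\|^2\leq\cN_J[\Phi]$. For $y,y+1\in J$,
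\[
(a_{y+1}-a_y)Y\Phi'=(f(y+1)-f(y))\Phi'-Y(a_{y+1}-a_y)\Phi.
\]
With \eqref{fbounds} this bounds $T_J[Y\Phi']$, and we obtain
\[
|\langle\Psi,[v_x,a^*(f)]\Phi\rangle|\leq C\,T_J[\Psi]^{1/2}\big(\ell^{-3}\cN_J[\Phi]+\ell^{-1}T_J[\Phi]\big)^{1/2}.
\]
Only intervals $J\subset I$ contribute, and each site lies in at most $R+1$ of them. By the Cauchy--Schwarz inequality and \eqref{local}, the sum over $x$ is at most $C\ell^{-5/2}\|\Psi\|_+\|\Phi\|_+$.

\medskip
\noindent\emph{The lattice: the tail.} We have
\[
\langle\Psi,[W,a^*(f)]\Phi\rangle=\sum_{x\neq y}w(|x-y|)f(x)\langle a_ya_x\Psi,a_y\Phi\rangle=\Sigma_1+\Sigma_2,
\]
where $\Sigma_1$ collects the terms with $|x-y|\leq\ell$. Pairing $(x,y)$ with $(y,x)$ gives
\[
\Sigma_1=\sum_{x,y\in I,\ 0<y-x\leq\ell}w(y-x)\big\langle a_ya_x\Psi,(f(x)a_y-f(y)a_x)\Phi\big\rangle.
\]
Write $f(x)a_y-f(y)a_x=f(x)(a_y-a_x)-(f(y)-f(x))a_x$, and telescope $a_y-a_x$. For each $r\geq1$, \eqref{fbounds} and \eqref{local} give
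\[
\sum_{x,y\in I,\ y-x=r}\|(f(x)a_y-f(y)a_x)\Phi\|^2\leq Cr^2\big(\ell^{-1}T_I[\Phi]+\ell^{-3}\cN_I[\Phi]\big)\leq Cr^2\ell^{-3}\|\Phi\|_+^2.
\]
Since $\|a_ya_x\Psi\|^2=(n_xn_y)[\Psi]$, the Cauchy--Schwarz inequality, \eqref{Hardy} and \eqref{local} imply
\[
|\Sigma_1|\leq C\ell^{-2}\Big(\frac1\ell\sum_{r\leq\ell}r^4w(r)^2\Big)^{1/2}\|\Psi\|_+\|\Phi\|_+.
\]
The average in parentheses tends to zero by (A4).

For $\Sigma_2$, put $f_y(x)=w(|x-y|)\one_{|x-y|>\ell}f(x)$ and $\omega=\sup_{r>\ell}r^2w(r)$, so that $\omega\to0$. Then $\|f_y\|\leq C\omega(\ell+|y-x_L|)^{-2}$, and
\[
|\Sigma_2|=\Big|\sum_y\langle a(f_y)a_y\Psi,a_y\Phi\rangle\Big|\leq C\omega\sum_y\frac{\|a_y\Psi\|\,\|a_y\Phi\|}{(\ell+|y-x_L|)^2}.
\]
We use Proposition \ref{PropA} on the half-lines $I_{2^m}$ with $2^m\leq\ell^2$, and $n_y\leq1$ on the remaining sites. This gives
\[
\sum_y\frac{\|a_y\Psi\|^2}{(\ell+|y-x_L|)^2}\leq C\Big(\ell^{-2}\sum_{m\geq0}4^{-m}2^{3m/2}+\ell^{-3}\Big)\|\Psi\|_+^2\leq C\ell^{-2}\|\Psi\|_+^2,
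\]
and likewise for $\Phi$. Thus $|\Sigma_2|\leq C\omega\ell^{-2}\|\Psi\|_+\|\Phi\|_+$, which completes the proof of \eqref{goal} on the lattice.

\medskip
\noindent\emph{The Lieb--Liniger model.} First let $\Phi$ and $\Psi$ be compactly supported and smooth up to the boundaries of $\W_n$ and $\W_{n+1}$. Such functions are dense in the form domains. The function $x\mapsto\Psi(y\cup x)$ is continuous, while $\sigma(x,y)$ jumps by $2(-1)^{i-1}$ as $x$ increases through $y_i$. Therefore
\begin{align}
\partial_i(a(f)\Psi)(y)&=\int_\R\sigma(x,y)f(x)\,\partial_{y_i}\Psi(y\cup x)\,dx-2(-1)^{i-1}f(y_i)\Psi(y\cup y_i),\label{LL1}\\
\int_\R\sigma(x,y)f'(x)\,\partial_x\Psi(y\cup x)\,dx&=-(a(f'')\Psi)(y)-2\sum_i(-1)^{i-1}f'(y_i)\Psi(y\cup y_i).\label{LL2}
\end{align}
Formulas \eqref{create} and \eqref{LL1}, together with the trace inequality, show that $a^*(f)$ and $a(f)$ act continuously between the form domains for $n$ and $n+1$ particles. So $\cR$ is well defined, and it suffices to prove \eqref{goal} for smooth functions.

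The potential contributes nothing to $\cR$, since $[\cU,a^*(f)]=a^*(Uf)$. Neither does the contact term, because $b_x^2$ commutes with both $a(f)$ and $a^*(f)$. Indeed, a double point does not change $\sigma$, and the two terms of \eqref{create} that omit one copy of a double point cancel each other.

By \eqref{create}, the gradient part of $H[\Psi,a^*(f)\Phi]$ is
\[
\int_{\W_n}\int_\R\sigma(x,y)\Big(f'(x)\Phi(y)\,\partial_x\overline{\Psi(y\cup x)}+f(x)\sum_i\partial_i\Phi(y)\,\partial_{y_i}\overline{\Psi(y\cup x)}\Big)dx\,dy.
\]
Substituting \eqref{LL1} and \eqref{LL2}, we find the exact formula
\[
\cR(\Psi,\Phi)=2\int_{\W_n}\sum_i(-1)^{i-1}\,\overline{\Psi(y\cup y_i)}\,\big(f(y_i)\partial_i\Phi(y)-f'(y_i)\Phi(y)\big)\,dy.
\]
Hence, by \eqref{fbounds} and \eqref{local},
\[
|\cR(\Psi,\Phi)|\leq2\int_I\|b_x^2\Psi\|\big(|f(x)|\,\|\partial_xb_x\Phi\|+|f'(x)|\,\|b_x\Phi\|\big)dx\leq C\ell^{-5/2}\|\Psi\|_+\|\Phi\|_+.
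\]
This proves \eqref{goal} and the proposition.\qed

\subsection{Proof of Corollary \ref{Cor}}
We must show that every particle number is selected by some chemical potential. This follows from the next lemma, whose proof is a positivity argument in the manner of Lieb and Mattis \cite{LM}.

\begin{lemma}\label{LemConv}
For every $n\geq1$ we have $E_{n+1}+E_{n-1}\geq2E_n$.
\end{lemma}

\begin{proof}
Take two independent copies of the gas, with bosonic fields $b_x$ and $\tilde b_x$ and with $2n$ particles in total. Introduce new bosonic fields $\alpha_x,\beta_x$ by the unitary change of variables
\[
b_x=(\alpha_x+i\beta_x)/\sqrt2,\qquad \tilde b_x=(\alpha_x-i\beta_x)/\sqrt2.
\]
The gradient and potential terms keep their form, while
\[
\|b_x^2\Xi\|^2+\|\tilde b_x^2\Xi\|^2=\tfrac12\|(\alpha_x^2-\beta_x^2)\Xi\|^2+2\|\alpha_x\beta_x\Xi\|^2.
\]
Regard $\Xi$ as a function of the positions of the $\alpha$- and $\beta$-particles. Then replacing $\Xi$ by $|\Xi|$ does not increase any term of the energy.

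Exchanging the two copies sends $\beta$ to $-\beta$. So the states invariant under the exchange are those with an even number of $\beta$-particles, and this subspace contains a nonnegative lowest eigenvector $\Xi$. Its eigenvalue is at most $E_{n+1}+E_{n-1}$, because the subspace contains the symmetrized product of the ground states with $n+1$ and $n-1$ particles.

Let $g\in L^2(\R)$ be strictly positive, and apply the operator
\[
b^*(g)^n\,\tilde b^*(g)^n=2^{-n}\big(\alpha^*(g)^2+\beta^*(g)^2\big)^n
\]
to the vacuum. The result is strictly positive on all configurations of $2n$ particles with an even number of $\beta$-particles, so it is not orthogonal to $\Xi$. Hence $\Xi$ has a nonzero component with $n$ particles in each of the original copies. This component is an eigenvector with the same eigenvalue, which is therefore at least $2E_n$.
\end{proof}

Put $\mu_N=E_N-E_{N-1}$. By Lemma \ref{LemConv}, the sequence $E_n-\mu_Nn$ is minimal at $n=N$. Since $E_0=0$ and $E_N\geq0$, convexity also gives
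\[
E_N/N\leq\mu_N\leq E_{2N}/N.
\]
A trial state with one particle in each of $2N$ consecutive unit intervals starting at the origin shows that $E_{2N}\leq CN$. For a lower bound, let $J$ be an interval of length $CN$ outside of which $V(x/N)\geq1$. For $0<\lambda\leq1$ we have $V(x/N)\geq\lambda-\lambda\one_J(x)$, so \eqref{Excl} gives
\[
E_N\geq\lambda N-\lambda-C\lambda^{3/2}N.
\]
Taking $\lambda$ small, we see that $\mu_N$ stays in a compact subset of $(0,\infty)$ for large $N$. The same is then true of the positive solution $u_N$ of $V(u_N)=\mu_N$.

Every subsequence has a further subsequence along which $u_N$ converges to some $u_*>0$, and this point satisfies \eqref{edge}. Along such a subsequence the $N$-particle ground state is a ground state of the Hamiltonian in Definition \ref{DefLL} with $L=N$. Theorems \ref{Thm1} and \ref{Thm2} apply, and their limits do not depend on the subsequence. This proves the corollary.\qed

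\end{document}
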